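\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{quest}[thm]{Question}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\cL}{c_{\mathrm{Lag}}}
\newcommand{\Amin}{A_{\min}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\kk}{\mathbf k}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\BB}{\mathcal B}
\newcommand{\GG}{\mathcal G}

\begin{document}

\title[The Lagrangian capacity of convex domains]{Almost extremal Lagrangian tori and the Lagrangian capacity of convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 53D12; Secondary 53D35}
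\keywords{Lagrangian capacity, Ekeland--Hofer capacities, extremal Lagrangian tori}

\begin{abstract}
K. Cieliebak and K. Mohnke asked whether the Lagrangian capacity of a convex set equals $\lim_{k\to\infty}c_k/k$, where $c_k$ is the $k$-th Ekeland--Hofer capacity. We show that the answer is negative in every dimension $2n\ge4$. More precisely, we compute both quantities for a family of convex domains obtained by making three dents in the four-dimensional disc, and for their stabilisations. In dimension four there are counterexamples arbitrarily $C^\infty$-close to the round disc. The proof attaches Laurent polynomials to a Lagrangian torus, which need not be monotone, by counting meromorphic discs. A torus that is too large for the dented disc would force one of these polynomials to be a square up to sign, and a parity argument excludes this.
\end{abstract}

\maketitle

\section{Introduction and results}

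We work in the standard symplectic vector space $(\C^n,\omega_0)$. We write $D^{2n}(R):=\{\pi|z|^2\le R\}$ and $D^{2n}:=D^{2n}(1)$, and we give $\CP^1$ total area one. Our areas thus differ from those in \cite{CM,DR} by a factor of $\pi$.

For a Lagrangian torus $L\subset\C^n$, let $\Amin(L)$ be the infimum of the positive symplectic areas of discs with boundary on $L$. K. Cieliebak and K. Mohnke \cite{CM} defined the \emph{Lagrangian capacity} of a star-shaped set $X\subset\C^n$ by
\[\cL(X):=\sup\{\Amin(L)\ :\ L\subset X\text{ a Lagrangian torus}\},\]
and called a torus \emph{extremal} if it attains this supremum. For the disc the following is known.

\begin{thm}[\cite{CM}, \cite{DR}]\label{thm:disc}
We have $\cL(D^{2n})=1/n$. Every extremal torus in $D^4$ lies in $S^3=\partial D^4$, and is the preimage under the Hopf map of an embedded circle dividing $\CP^1$ into two parts of equal area.
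\end{thm}

The second statement is due to G. Dimitroglou Rizell. That extremal tori lie on the boundary was later proved for all $D^{2n}$ by S. Faisal \cite{Fa}.

Let $c_k$ denote the Ekeland--Hofer capacities \cite{EH}. Since $c_k(D^{2n})=\lceil k/n\rceil$, the Lagrangian capacity of the disc is the growth rate of this sequence. Cieliebak and Mohnke conjectured a formula for ellipsoids which gives the same relation, see also \cite{CHLS}, and they raised the following problem in the introduction of \cite{CM}.

\begin{quest}\label{q}
Does $\cL(X)=\lim_{k\to\infty}c_k(X)/k$ hold for all convex $X\subset\C^n$?
\end{quest}

The evidence so far has been positive. M. Pereira \cite{Pe} proved the equality for four-dimensional convex toric domains. J. Gutt, M. Pereira and V. Ramos \cite{GPR} showed that all cube-normalised capacities agree on monotone toric domains. S. Faisal and Y. Li \cite{FL} used chain level string topology to bound $\cL$ in terms of the Gutt--Hutchings capacities for Liouville domains of any dimension. To our knowledge, no upper bound for $\cL$ smaller than $\inf_kc_k/k$ was previously known for any convex domain.

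We answer Question \ref{q} by computing both sides for the following domains. On $\C^2$ put $\mu_j:=\pi|z_j|^2$ and $\mu:=\mu_1+\mu_2$, and let $h:=\mu_1/\mu\colon\CP^1\to[0,1]$. The cap $\{h\ge1-A\}$ has area $A$. Fix pairwise disjoint smooth closed discs $\Delta_1,\Delta_2,\Delta_3\subset\CP^1$ of areas $A_1\ge A_2\ge A_3$ such that
\begin{equation}\label{eq:areas}
A_2+A_3>1/2.
\end{equation}
For example, all three areas may equal $3/10$. Note that $A_1<1/2$. Choose area-preserving diffeomorphisms $\psi_i$ of $\CP^1$ with $\psi_i(\Delta_i)=\{h\ge1-A_i\}$, and set $h_i:=h\circ\psi_i$. For an integer $q\ge1$ define
\[X_q:=\bigl\{z\in D^4\ :\ \bigl(q-1+h_i([z])\bigr)\,\mu(z)\le q-A_i\ \text{ for }i=1,2,3\bigr\}.\]
This is the disc $D^4$ with a dent of depth $A_i/q$ above each $\Delta_i$. Our main result is the following.

\begin{thm}\label{thm:main}
Let $n\ge2$ and $Y:=X_q\times D^{2n-4}(n)\subset\C^n$, so that $Y=X_q$ if $n=2$. Then:
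\begin{enumerate}
\item $Y$ is convex when $q$ is sufficiently large;
\item $k/2\le c_k(Y)\le\lceil k/2\rceil$ for all $k\ge1$;
\item $\displaystyle\cL(Y)=\cL(X_q\times\C^{n-2})=\frac{2q-A_2-A_3}{4q-1}<\frac12$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:main}
For every $n\ge2$ there is a compact strictly convex domain $Z\subset\C^n$ with smooth boundary such that
\[\cL(Z)<\inf_{k}\frac{c_k(Z)}{k}.\]
For $n=2$ it can be taken arbitrarily $C^\infty$-close to $D^4$.
\end{cor}

The cube $D^2(a)^n$ has $c_k=ka$ and contains a torus with $\Amin=a$. For $\cL(Z)<a\le\inf_kc_k(Z)/k$ it therefore does not embed symplectically into $Z$, although no Ekeland--Hofer capacity forbids this. For convex toric targets these capacities give the sharp obstruction \cite{GH}.

Condition \eqref{eq:areas} implies that a circle bisecting $\CP^1$ must meet one of the discs $\Delta_i$. By Theorem \ref{thm:disc}, no torus in $X_q$ has $\Amin=1/2$. This does not bound the supremum, because almost extremal tori need not stay near $S^3$. For instance, the Chekanov torus over a curve enclosing nearly all of a half-disc passes close to the origin. The upper bound in Theorem \ref{thm:main} amounts to the following quantitative substitute.

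\begin{cor}\label{cor:stab}
Let $L\subset D^4\times\C^{n-2}$ be a Lagrangian torus with
\[\Amin(L)>\frac12-\frac{2A_2+2A_3-1}{8q-2}.\]
Then $L$ contains a point $(z,z')$ with $[z]\in\Delta_1\cup\Delta_2\cup\Delta_3$ and $\mu(z)>1-\frac1{2q}$.
\end{cor}

To prove the upper bound we count meromorphic discs with boundary on $L$. Discs with a pole in an arbitrary direction of $\C^2$ give a Laurent polynomial $V\in\Z[H_1(L)]$. Discs with a pole pointing into the $i$-th dent give a polynomial $W_i$. If $\Amin(L)$ is too large, then $W_iW_j=\pm V$ for all $i\neq j$, and hence $V=\pm W_1^2$. On the other hand, there is a polynomial $w$ for which $W_1w$ has constant term $\pm1$ and $Vw^2$ has constant term $\pm2$. These facts are incompatible modulo two. At most one disc bubble ever appears, and it has minimal area, so classical transversality suffices in all dimensions.

Several ingredients have well-known precursors. The polynomials are versions of the Seidel element \cite{Se} for loops of Lagrangians \cite{AS,HL}, used below the bubbling threshold in the manner of Y. Chekanov \cite{Ch}. The identities for constant terms are analogues of D. Tonkonog's period formula for monotone tori \cite{To}, and the cobordisms proving them are modelled on K. Fukaya's string topology argument \cite{Fu}. The shape of $X_q$ was suggested by the median quasi-state of M. Entov and L. Polterovich \cite{EP}, which cannot distinguish an equator from a graph whose complementary regions have area at most one half.

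\section{Preliminaries}\label{sec:prel}

The function $\mu$ generates the Hopf action, with period one, and the reduced space at the level $\mu=t$ is $\CP^1$ with area $t$. If $f$ is a Hamiltonian on $\CP^1$, the flow of $\mu(z)f([z])$ on $\C^2\setminus\{0\}$ preserves $\mu$, commutes with complex scalars, and covers the flow of $f$.

Let $\GG$ be the group of symplectomorphisms $\Psi$ of $\C^2$ which, on the set $\{\mu\ge1/2\}$, preserve $\mu$ and commute with multiplication by complex scalars of modulus at least one. Such a $\Psi$ covers an area-preserving diffeomorphism $\psi$ of $\CP^1$. Let $\GG_i\subset\GG$ be the subset where $\psi=\psi_i$ on $\Delta_i$. Put $\tau(z_1,z_2):=(z_2,z_1)$.

\begin{lem}\label{lem:group}
The sets $\GG$ and $\GG_i$ are path connected. For $i\ne j$ there is a $\Psi\in\GG_i$ with $\tau\Psi\in\GG_j$. For $\Psi\in\GG$ we have $\mu\le1$ on $\Psi(X_q)$, and for $\Psi\in\GG_i$ we have in addition
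\begin{equation}\label{eq:dent}
q\mu_1+(q-1)\mu_2\le q-A_i\quad\text{on }\Psi(X_q).
\end{equation}
\end{lem}

\begin{proof}
Paths of area-preserving diffeomorphisms of $\CP^1$ lift to $\GG$, by cutting off the Hamiltonians $\mu f$ near the origin. An element of $\GG$ covering the identity is a scalar times a symplectomorphism supported in $D^4(1/2)$. These form a connected group by Gromov's theorem \cite{Gr}, see \cite[Section 9.5]{MS}. The group of area-preserving diffeomorphisms of $\CP^1$ is connected, and so is the subgroup fixing a disc pointwise. This gives the first claim.

The caps $\{h\ge1-A_i\}$ and $\{h\le A_j\}$ are disjoint. By Moser's argument some area-preserving diffeomorphism equals $\psi_i$ on $\Delta_i$ and $\tau\psi_j$ on $\Delta_j$. Any lift of it proves the second claim.

The bound on $\mu$ is clear. The left side of \eqref{eq:dent} is $(q-1+h)\mu$. Where $\mu\le1/2$ it is at most $q/2\le q-A_i$. Elsewhere, \eqref{eq:dent} is the defining inequality of $X_q$ above $\psi(\Delta_i)$, and it follows from $h\le1-A_i$ above the complement.
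\end{proof}

We use the following properties of the capacities $c_k$.

\begin{thm}[{\cite[Theorem 1.1]{GH}, \cite{GR}}]\label{thm:GH}
The $c_k$ are monotone under inclusion and satisfy $c_k(rX)=r^2c_k(X)$. If $X\subset\C^n$ is a smooth star-shaped domain with nondegenerate Reeb flow on its boundary, then $c_k(X)$ is the action of a closed Reeb orbit of Conley--Zehnder index $2k+n-1$.
\end{thm}

This is proved in \cite{GH} for the Gutt--Hutchings capacities. By \cite{GR} these agree with the Ekeland--Hofer capacities on star-shaped domains; that identification is used nowhere else. We also recall that $c_k$ of the ellipsoid $\{\sum\pi|z_j|^2/a_j\le1\}$ is the $k$-th smallest of the positive integer multiples of the $a_j$, listed with repetitions.

Now let $L\subset\C^n$ be a Lagrangian torus, with a fixed orientation and spin structure. We denote by $\sigma\colon H_1(L)\to\R$ its area class and by $m\colon H_1(L)\to2\Z$ its Maslov class. Since $\sigma\ne0$ by \cite{Gr}, the condition $a:=\Amin(L)>0$ means that $\sigma(H_1(L))=a\Z$.

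We write the monomials of the integral domain $\Z[H_1(L)]$ as $\mathsf x^\gamma$, and the constant term of $f$ as $\langle f\rangle$. A \emph{vector field} $\xi$ is a finitely supported family of classes $\xi_\gamma\in H^1(L;\Z)$, indexed by $\gamma\in H_1(L)$. It defines a derivation and has a divergence:
\[\xi(\mathsf x^\beta):=\sum_\gamma\xi_\gamma(\beta)\,\mathsf x^{\beta+\gamma},\qquad\dv\xi:=\sum_\gamma\xi_\gamma(\gamma)\,\mathsf x^\gamma.\]
For all $f\in\Z[H_1(L)]$ we have
\begin{equation}\label{eq:parts}
\langle f\dv\xi\rangle=-\langle\xi(f)\rangle,\qquad\langle f^2\rangle\equiv\langle f\rangle\pmod2.
\end{equation}
The first identity is checked on monomials. The second holds because squaring is additive modulo two and $H_1(L)$ is torsion-free.

\begin{lem}\label{lem:loops}
Let $N$ be a closed oriented manifold and $f\colon S^1\times N\to L$ a map whose loops $f(\cdot,y)$ all represent $\gamma$. Put $f_0:=f(0,\cdot)$.
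\begin{enumerate}
\item If $\dim N=n-1$, then $\deg f=\pm\phi(\gamma)$, where $\phi\in H^1(L;\Z)$ is Poincar\'e dual to $(f_0)_*[N]$ and the sign depends only on $n$.
\item If $f_0$ is constant, then $f_*[S^1\times N]$ equals $(\#N)\gamma$ when $\dim N=0$, and vanishes when $\dim N>0$.
\end{enumerate}
\end{lem}

\begin{proof}
Identify $L$ with $\R^n/\Z^n$ and $S^1$ with $\R/\Z$. Maps to a torus are determined up to homotopy by their action on $H^1$. Hence $f$ is homotopic to $(\theta,y)\mapsto f_0(y)+\theta\gamma$, for which both claims are clear.
\end{proof}

Finally we list the standard facts on pseudoholomorphic discs that will be used. These are Gromov compactness \cite{Fr}, transversality for generic domain-dependent almost complex structures \cite{MS}, and gluing at a single transverse boundary node \cite{BC,FOOO}. The spin structure orients all moduli spaces. Gluing respects these orientations up to a sign which, since all Maslov indices are even, does not depend on the homology classes involved \cite[Chapter 8]{FOOO}. We shall never need the value of such a sign.

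By Lazzarini's decomposition theorem \cite{La}, the class of a non-simple $J$-holomorphic disc is a sum of at least two classes of non-constant $J$-holomorphic discs. Discs of area $a$ are therefore simple, and they cannot bubble. Let $J$ be generic, tame, and standard outside a large ball, and let $\sigma(\beta)=a$. The space $\BB(\beta)$ of unparametrised $J$-holomorphic discs in the class $\beta$ with one boundary marked point is then a closed oriented manifold of dimension $n-2+m(\beta)$. It is empty for all but finitely many such $\beta$. We put
\begin{equation}\label{eq:w}
w:=\sum_{\sigma(\beta)=a,\ m(\beta)=2}w_\beta\,\mathsf x^\beta,\qquad w_\beta:=\deg(\ev\colon\BB(\beta)\to L).
\end{equation}

\section{The proofs of Corollaries \ref{cor:main} and \ref{cor:stab}}

Take $q$ so large that $Y$ is convex. For any $\eta>0$ there is a smooth strictly convex domain $Z$ with $Y\subset Z\subset(1+\eta)Y$. By Theorem \ref{thm:main} we have $c_k(Z)\ge k/2$ for all $k$, while $\cL(Z)\le(1+\eta)^2\cL(Y)<1/2$ if $\eta$ is small.

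To obtain examples near $D^4$, choose disjoint discs $\Delta_i'$ containing the $\Delta_i$ in their interiors. Let $X_1'$ be the domain that they define for $q=1$. Let $f\ge0$ be a smooth function on $\CP^1$ which is positive on $\bigcup\Delta_i$ and supported in the interior of $\bigcup\Delta_i'$. The domains
\[Z_s:=\{z\ :\ \mu(z)\le1-sf([z])\}\]
converge smoothly to $D^4$ as $s\to0$, so they are strictly convex for small $s$. For small $s>0$ we also have $X_1'\subset Z_s$, and thus $c_k(Z_s)\ge k/2$. Moreover $Z_s\subset X_q$ as soon as $qsf\ge1/2$ on $\bigcup\Delta_i$, and thus $\cL(Z_s)<1/2$. This proves Corollary \ref{cor:main}.

The lower bound on $\Amin(L)$ in Corollary \ref{cor:stab} is the value in Theorem \ref{thm:main}(3). Hence $L$ has a point $(z,z')$ with $z\in D^4\setminus X_q$. For some $i$ we then have $h_i([z])>1-A_i$ and $q\mu(z)>q-A_i>q-1/2$, as claimed.\qed

\section{The proof of Theorem \ref{thm:main}}

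Write points of $\C^n$ as $(z,z')\in\C^2\times\C^{n-2}$. We have $Y=\{\max_jF_j\le1\}$, where
\[F_0:=\mu,\qquad F_i:=\frac{q-1+h_i}{q-A_i}\,\mu\quad(i=1,2,3),\qquad F_4:=\frac{\pi|z'|^2}{n}.\]
These functions are homogeneous of degree two. As $q\to\infty$, the $F_i$ with $i=1,2,3$ converge smoothly to $\mu$ away from $z=0$. They are therefore convex for large $q$, which proves part (1).

\subsection{The Ekeland--Hofer capacities}

For every $\eta>0$ and all sufficiently large $R$, the domain $Y$ lies in the ellipsoid with parameters $(1+\eta,1+\eta,R,\dots,R)$. This gives $c_k(Y)\le\lceil k/2\rceil$.

For the lower bound we estimate the mean index $\hat\imath$ of closed orbits. Recall that $\hat\imath$ is a continuous homogeneous quasimorphism on the universal cover of the linear symplectic group \cite{BG}. For a nondegenerate Reeb orbit on a star-shaped hypersurface in $\C^n$, it differs from the Conley--Zehnder index by at most $n-1$ \cite{SZ}.

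Each $F_j$ has a periodic flow. For $i=1,2,3$, a homogeneous lift of $\psi_i$ conjugates $F_i$ to $(q\mu_1+(q-1)\mu_2)/(q-A_i)$ on the simply connected set $\C^2\setminus\{0\}$. So the linearised flow of $F_j$ up to time $t$ has mean index $\nu_jt+O(1)$, where
\[\nu_0=4,\qquad\nu_i=\frac{2(2q-1)}{q-A_i}\quad(i=1,2,3),\qquad\nu_4=\frac{2(n-2)}{n}.\]
All these rates are at most $4$, because $A_i<1/2$.

We smooth the maximum as follows. Let $\chi$ be a smooth probability density supported in $[1,1+\eta]$, and put
\[G(x_0,\dots,x_4):=\int\max_j(\lambda_jx_j)\prod_j\chi(\lambda_j)\,d\lambda_j.\]
This function is smooth on $[0,\infty)^5\setminus\{0\}$ and homogeneous of degree one. It satisfies $G\ge\max_jx_j$, $\partial_jG\ge0$ and $\sum_j\partial_jG\le1+\eta$. It does not depend on $x_j$ where $(1+\eta)x_j<\max_lx_l$. Hence $F:=G(F_0,\dots,F_4)$ is smooth away from the origin, and $Y':=\{F\le1\}$ is a smooth star-shaped domain inside $Y$. The Reeb flow on $\partial Y'$ is the Hamiltonian flow of $F$.

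For $i=1,2,3$, the function $F_i$ contributes to $F$ only above a small neighbourhood of $\Delta_i$. For small $\eta$ these neighbourhoods are disjoint. Near any orbit, $F$ is thus a function of $F_0$, $F_4$ and at most one further $F_i$. These functions Poisson commute, so the numbers $G_j:=\partial_jG(F_0,\dots,F_4)$ are constant along the orbit. The linearised flow of $F$ at time $t$ is the product of the linearised flows of the $F_j$ at the times $tG_j$ and of a unipotent shear, whose mean index vanishes. By iterating, we see that a closed orbit of action $T$ has
\[\hat\imath=T\sum_jG_j\nu_j\le4(1+\eta)T.\]

Now apply Theorem \ref{thm:GH} to nondegenerate domains converging smoothly to $Y'$, and pass to a limit of the resulting orbits. We obtain a closed orbit on $\partial Y'$ of action $c_k(Y')$ with $\hat\imath\ge2k$. Therefore $c_k(Y)\ge c_k(Y')\ge k/(2+2\eta)$. Letting $\eta\to0$ proves part (2).

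\subsection{Almost extremal tori invariant under the Hopf action}

Put
\[\epsilon_0:=\frac{2A_2+2A_3-1}{4q-1},\qquad a_0:=\frac{1-\epsilon_0}{2}=\frac{2q-A_2-A_3}{4q-1}.\]
From \eqref{eq:areas} and $2A_2+A_3<1$ we get
\begin{equation}\label{eq:eps}
0<\epsilon_0<\frac{A_3}{4q-1}<\frac19.
\end{equation}

Let $s$ be slightly larger than $\epsilon_0$ and put $t:=1-s$. The set $X_q\cap\{\mu=t\}$ is the Hopf preimage of the complement of three open discs in $\CP^1$. The $i$-th disc lies in $\Delta_i$ and has area $(A_i-qs)/t$. The first has area less than $1/2$. The inequality $s>\epsilon_0$ says precisely that the other two have total area less than $1/2$.

There is consequently an embedded circle bisecting $\CP^1$, with the first disc on one side and the other two on the other. Its preimage in $\{\mu=t\}$ is a Lagrangian torus in $X_q$ whose area group is $(t/2)\Z$. The product of this torus with $n-2$ circles of area $t/2$ lies in $Y$ and has the same area group. Hence $\cL(Y)\ge a_0$.

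It remains to prove that $\cL(X_q\times\C^{n-2})\le a_0$.

\subsection{Meromorphic discs}

In this subsection and the next two, $L\subset\C^n$ is any Lagrangian torus with $a=\Amin(L)>0$. For $\kk=(k_1,k_2)\in\Z_{\ge0}^2$ put $|\kk|:=k_1+k_2$ and
\[e(\kk):=\max_L\,(k_1\mu_1+k_2\mu_2)-|\kk|a.\]
We call $\kk$ \emph{admissible} for $L$ if $e(\kk)<a$. Note that $e$ is subadditive and that $e(0)=0$.

Let $\DD\subset\C$ be the closed unit disc. For $r\in[0,1)$ and two vectors $\kk,\kk'$, put $b_r(\zeta):=(\zeta+r)/(1+r\zeta)$ and
\[g(\zeta):=\operatorname{diag}\bigl(\zeta^{k_1}b_r(\zeta)^{k_1'},\ \zeta^{k_2}b_r(\zeta)^{k_2'},\ 1,\dots,1\bigr).\]
Fix an open ball $B\supset L$ centred at the origin and a small $\delta>0$. A \emph{perturbation datum} is a smooth family $J_\zeta$, $\zeta\in\DD$, of almost complex structures on $\C^n$ such that:
\begin{itemize}
\item $J_\zeta$ is $\delta$-close to $i$ in $C^0$, and equals $i$ outside $B$;
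\item $J_\zeta=i$ if $|\zeta|\le1/2$ or $|b_r(\zeta)|\le1/2$;
\item for $\zeta\in\partial\DD$, the structure $J_\zeta=J$ is independent of $\zeta$.
\end{itemize}
Such data form a contractible space. A \emph{disc with poles $\kk$ at $0$ and $\kk'$ at $-r$} is a map $u\colon\DD\setminus\{0,-r\}\to\C^n$ such that
\[du\circ i=J_\zeta(u)\circ du,\qquad u(\partial\DD)\subset L,\qquad U:=gu\text{ extends smoothly over }\DD.\]
So $\kk$ and $\kk'$ bound the orders of the poles of the first two coordinates. The \emph{class} of $u$ is $\gamma=[u|_{\partial\DD}]\in H_1(L)$. By the Riemann--Roch theorem, the index of $u$ is $n+m(\gamma)+2|\kk|+2|\kk'|$. The poles add only complex directions to the index bundle, so the spin structure provides orientations as usual. When $\kk'=0$ we take $r=0$, and we write $\MM(\kk,\gamma)$ for the space of solutions in the class $\gamma$. We do not divide by automorphisms.

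\begin{lem}\label{lem:energy}
Suppose that $e(\kk)+e(\kk')<a$. If $\delta$ is small enough, independently of $r$, then the following hold.
\begin{enumerate}
\item Every solution satisfies $\sigma(\gamma)\ge-(|\kk|+|\kk'|)a$.
\item Given an upper bound on $\sigma(\gamma)$, the maps $U$ have uniformly bounded images and energies. For fixed $r$, a sequence of such solutions has a subsequence converging to a solution with finitely many $J$-holomorphic disc bubbles attached.
\item For fixed $r$, the solutions for which equality holds in \textup{(1)} form a compact space.
\end{enumerate}
\end{lem}

\begin{proof}
We have $|u|\ge|U|$, so $U$ is holomorphic wherever it leaves $B$. By the maximum principle $U(\DD)\subset\overline B$. On $\partial\DD$ the matrix $g$ is unitary, and Stokes' theorem gives
\begin{align*}
\int_\DD U^*\omega_0=\sigma(\gamma)&+\int_{\partial\DD}(k_1\mu_1+k_2\mu_2)(u)\,\frac{d\arg\zeta}{2\pi}\\
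&+\int_{\partial\DD}(k_1'\mu_1+k_2'\mu_2)(u)\,\frac{d\arg b_r}{2\pi}.
\end{align*}
Both boundary integrals are taken against probability measures. Hence
\begin{equation}\label{eq:area}
\int_\DD U^*\omega_0\le\sigma(\gamma)+(|\kk|+|\kk'|)a+e(\kk)+e(\kk').
\end{equation}

At points where $J_\zeta(u)\ne i$, both $u$ and $g^{-1}$ are uniformly bounded. There we get $|\bar\partial U|=|g\,\bar\partial u|\le C\delta(|dU|+|dg|)$, and elsewhere $\bar\partial U=0$. The integral of $|dg|^2$ is bounded independently of $r$, by conformal invariance. For small $\delta$ it follows that
\[\int_\DD U^*\omega_0\ge\frac14\int_\DD|dU|^2-C\delta^2.\]
Together with \eqref{eq:area} this bounds the energy. It also gives $\sigma(\gamma)>-(|\kk|+|\kk'|+1)a$ for small $\delta$, and (1) follows because $\sigma(\gamma)\in a\Z$.

Near the poles the maps $U$ are holomorphic and bounded. Away from the poles the maps $u$ have bounded energy, so Gromov compactness applies. There are no sphere bubbles in $\C^n$. This proves (2). A disc bubble has area at least $a$, and the main component of a limit obeys (1). This proves (3).
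\end{proof}

From now on $\delta$ is so small that the lemma applies to the finitely many vectors that we use. Non-constant solutions are regular for generic data, since $J_\zeta$ can be perturbed freely near $\partial\DD$. Constant solutions are regular because $\delta$ is small.

Let $\kk$ be admissible. If $\sigma(\gamma)=-|\kk|a$, then $\MM(\kk,\gamma)$ is a closed oriented manifold, and it is empty for all but finitely many such $\gamma$. Writing $\ev_\zeta(u):=u(\zeta)$, we define
\[S_\kk(L):=\sum_{\sigma(\gamma)=-|\kk|a,\ m(\gamma)=-2|\kk|}\deg\bigl(\ev_1\colon\MM(\kk,\gamma)\to L\bigr)\,\mathsf x^\gamma\ \in\ \Z[H_1(L)].\]
Without poles, a solution of area zero is constant. Hence $S_0(L)=\pm1$. For example, the product torus with all areas equal to $a$ has $S_\kk=\pm\mathsf x_1^{-k_1}\mathsf x_2^{-k_2}$.

\begin{prop}\label{prop:inv}
The polynomial $S_\kk(L)$ does not depend on the perturbation datum. If $\Psi_s$ is a smooth path of symplectomorphisms of $\C^n$ and $\kk$ is admissible for every $\Psi_s(L)$, then $S_\kk(\Psi_s(L))$ is independent of $s$. Here $\Psi_s$ is used to transport homology classes, orientations and spin structures.
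\end{prop}

\begin{proof}
The area and Maslov classes do not depend on $s$, and the estimates of Lemma \ref{lem:energy} are uniform in compact families. The parametrised moduli spaces are therefore compact oriented cobordisms.
\end{proof}

\subsection{A product formula}

\begin{prop}\label{prop:prod}
If $\kk$ and $\kk'$ are non-zero and admissible, and $e(\kk)+e(\kk')<a$, then $S_{\kk+\kk'}(L)=\pm S_\kk(L)S_{\kk'}(L)$.
\end{prop}

\begin{proof}
Fix a class $\gamma$ with $\sigma(\gamma)=-(|\kk|+|\kk'|)a$ and $m(\gamma)=-2(|\kk|+|\kk'|)$, and fix a generic point $x\in L$. Consider the pairs $(r,u)$, where $r\in[0,1)$ and $u$ is a disc in the class $\gamma$ with poles $\kk$ at $0$ and $\kk'$ at $-r$, such that $u(1)=x$.

As $r\to1$ the domain splits into two discs, with coordinates $\zeta$ and $b_r$. The point $-1$ of the first is joined to the point $1$ of the second. We use a generic family of data which, for $r$ near $1$, is obtained by gluing generic data on these two discs that equal $J$ near the node.

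The pairs $(r,u)$ form an oriented one-manifold. Its boundary at $r=0$ counts the coefficient of $\mathsf x^\gamma$ in $S_{\kk+\kk'}$. By Lemma \ref{lem:energy} it is compact over compact subsets of $[0,1)$.

A limit as $r\to1$ contains components $u'\in\MM(\kk,\gamma')$ and $u''\in\MM(\kk',\gamma'')$. By admissibility, $\sigma(\gamma')\ge-|\kk|a$ and $\sigma(\gamma'')\ge-|\kk'|a$. Hence both are equalities and there are no bubbles. By gluing, the ends at $r=1$ correspond to the pairs $(u',u'')$ with
\[\gamma'+\gamma''=\gamma,\qquad u'(1)=x,\qquad u'(-1)=u''(1).\]

For a given $\gamma'$, let $Z:=\ev_1^{-1}(x)\subset\MM(\kk,\gamma')$. This is a closed manifold of dimension $m(\gamma')+2|\kk|$. Up to the gluing sign, the number of ends is the intersection number of the cycles $\ev_{-1}\colon Z\to L$ and $\ev_1\colon\MM(\kk',\gamma'')\to L$. Moving the marked point from $-1$ to $1$ along the boundary shows that $\ev_{-1}|_Z$ is homotopic to a constant. The intersection number therefore vanishes unless $\dim Z=0$. In that case it is the product of the coefficients of $\mathsf x^{\gamma'}$ in $S_\kk$ and of $\mathsf x^{\gamma''}$ in $S_{\kk'}$.
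\end{proof}

\subsection{The main step: two constant terms}

\begin{prop}\label{prop:const}
Suppose that $(1,0)$ and $(1,1)$ are admissible for $L$. Let $w$ be the polynomial \eqref{eq:w} for a generic $J$ close to $i$. Then
\[\langle S_{(1,0)}\,w\rangle=\pm1,\qquad\langle S_{(1,1)}\,w^2\rangle=\pm2.\]
In particular $S_{(1,1)}\ne0$ and $S_{(1,1)}\ne\pm S_{(1,0)}^2$.
\end{prop}

\begin{proof}
Put $\kk_0:=(0,0)$, $\kk_1:=(1,0)$ and $\kk_2:=(1,1)$. For $j=1,2$ we shall find a vector field $\xi^j$ such that
\begin{equation}\label{eq:two}
S_{\kk_j}=\pm\dv\xi^j,\qquad S_{\kk_{j-1}}=\pm\xi^j(w).
\end{equation}
Granting this, \eqref{eq:parts} gives
\begin{gather*}
\langle S_{\kk_1}w\rangle=\pm\langle\xi^1(w)\rangle=\pm1,\\
\langle S_{\kk_2}w^2\rangle=\pm\langle\xi^2(w^2)\rangle=\pm2\langle w\,\xi^2(w)\rangle=\pm2\langle S_{\kk_1}w\rangle=\pm2.
\end{gather*}
If we had $S_{\kk_2}=\pm S_{\kk_1}^2$, then $f:=S_{\kk_1}w$ would have $\langle f\rangle$ odd and $\langle f^2\rangle$ even, contradicting \eqref{eq:parts}. So it remains to prove \eqref{eq:two}.

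\smallskip
\emph{The definition of $\xi^j$.} We use a generic datum with boundary value $J$. For $u\in\MM(\kk_j,\gamma)$, let $\rho(u)\in\C$ be the residue at $0$ of the $j$-th coordinate of $u$. The zero set of $\rho$ is $\MM(\kk_{j-1},\gamma)$.

Suppose that $\sigma(\gamma)=-ja$. Since $\kk_{j-1}$ is admissible, Lemma \ref{lem:energy}(1) shows that this zero set is empty, for every datum. Therefore
\[\NN(\gamma):=\{u\in\MM(\kk_j,\gamma)\ :\ \rho(u)\in\R_{>0}\}\]
is a closed oriented manifold of dimension $n-1+m(\gamma)+2j$. If in addition $m(\gamma)=-2j$, let $\xi^j_\gamma\in H^1(L;\Z)$ be Poincar\'e dual to $(\ev_1)_*[\NN(\gamma)]$. For all other $\gamma$ put $\xi_\gamma^j:=0$.

\smallskip
\emph{The first identity.} Let $\sigma(\gamma)=-ja$ and $m(\gamma)=-2j$. If $u$ is a solution for the datum $J_\zeta$, then $u(e^{i\theta}\,\cdot)$ is a solution for $J_{e^{i\theta}\zeta}$, with residue $e^{-i\theta}\rho(u)$. Choose a generic family of data $J^{s,\theta}$, for $s\in[0,1]$ and $\theta\in\R/2\pi\Z$, with $J^{0,\theta}_\zeta=J_\zeta$ and $J^{1,\theta}_\zeta=J_{e^{i\theta}\zeta}$. Consider the triples $(s,\theta,u)$ in which $u$ is a disc in the class $\gamma$ with pole $\kk_j$ for $J^{s,\theta}$, and $e^{i\theta}\rho(u)\in\R_{>0}$.

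There is no bubbling and $\rho$ never vanishes, so these triples form a compact oriented cobordism. At $s=0$ the angle is determined by $u$, and we obtain $\MM(\kk_j,\gamma)$. At $s=1$ we obtain $S^1\times\NN(\gamma)$, on which $\ev_1$ becomes the map $(\theta,u)\mapsto u(e^{i\theta})$. By Lemma \ref{lem:loops}(1) this map has degree $\pm\xi^j_\gamma(\gamma)$. This proves $S_{\kk_j}=\pm\dv\xi^j$.

\smallskip
\emph{The second identity.} Now let $\sigma(\gamma)=-(j-1)a$ and $m(\gamma)=-2(j-1)$. These are the only classes that can occur on either side of the identity. For a generic point $x\in L$ consider the oriented one-manifold
\[\mathcal P:=\{u\in\MM(\kk_j,\gamma)\ :\ \rho(u)\in\R_{\ge0},\ u(1)=x\}.\]
Its boundary is the set where $\rho=0$, which counts the coefficient of $\mathsf x^\gamma$ in $S_{\kk_{j-1}}$.

By Lemma \ref{lem:energy}, a sequence in $\mathcal P$ without a limit in $\mathcal P$ develops exactly one bubble. Its class $\beta$ has $\sigma(\beta)=a$. The residues converge, so the main component $u$ lies in $\NN(\gamma-\beta)$. We have
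\[\dim\NN(\gamma-\beta)=n+1-m(\beta),\qquad\dim\BB(\beta)=n-2+m(\beta).\]
Since $x$ is generic, there are two cases.

If $m(\beta)\le0$, then no disc in $\BB(\beta)$ passes through $x$. So $u(1)=x$, and the bubble is attached at another boundary point. Let $Z:=\ev_1^{-1}(x)\subset\NN(\gamma-\beta)$, a closed manifold of dimension $1-m(\beta)>0$. The configurations in question are the intersections of $\ev\colon\BB(\beta)\to L$ with the cycle
\[S^1\times Z\to L,\qquad(\theta,u)\mapsto u(e^{i\theta}).\]
This cycle is null-homologous by Lemma \ref{lem:loops}(2), so their signed count is zero.

If $m(\beta)\ge2$, then $x\notin\ev_1(\NN(\gamma-\beta))$. So the bubble is attached at $1$ and carries the marked point mapping to $x$. Let $Z':=\ev^{-1}(x)\subset\BB(\beta)$, a closed manifold of dimension $m(\beta)-2$. The boundaries of the discs in $Z'$ form an oriented circle bundle, which the marked point trivialises. The configurations in question are the intersections of the resulting cycle $S^1\times Z'\to L$ with $\ev_1\colon\NN(\gamma-\beta)\to L$. By Lemma \ref{lem:loops}(2), this cycle is null-homologous if $m(\beta)>2$, and it represents $w_\beta\beta$ if $m(\beta)=2$. In the latter case the signed count is $\pm w_\beta\,\xi^j_{\gamma-\beta}(\beta)$.

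For generic data all these intersections are transverse, and by gluing each of them is the limit of exactly one end of $\mathcal P$. The signed number of ends is therefore $\pm\sum_\beta w_\beta\,\xi^j_{\gamma-\beta}(\beta)$. Up to sign this is the coefficient of $\mathsf x^\gamma$ in $\xi^j(w)$, which proves \eqref{eq:two}.
\end{proof}

\subsection{Three dents force a square root}

Suppose that $L\subset X_q\times\C^{n-2}$ is a Lagrangian torus with $a=\Amin(L)>a_0$. Put $\epsilon:=1-2a<\epsilon_0$. From \eqref{eq:eps} we get
\begin{equation}\label{eq:small}
2\epsilon<\frac{A_3}{q},\qquad r\epsilon<\frac16<a\quad\text{for }1\le r\le2q-1.
\end{equation}
We let $\GG$ act on the first factor of $\C^2\times\C^{n-2}$, and for $\Psi\in\GG$ we identify $H_1(\Psi(L))$ with $H_1(L)$ by means of $\Psi$.

For every $\Psi\in\GG$, the torus $\Psi(L)$ satisfies $e(r,r)\le r\epsilon$. In particular $(1,1)$ is admissible. By Lemma \ref{lem:group} and Proposition \ref{prop:inv}, the polynomial
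\[V:=S_{(1,1)}(\Psi(L))\]
does not depend on $\Psi\in\GG$. Proposition \ref{prop:prod} and \eqref{eq:small} give, by induction,
\begin{equation}\label{eq:V}
S_{(r,r)}(\Psi(L))=\pm V^r\qquad\text{for }1\le r\le2q-1.
\end{equation}

Next let $\Psi\in\GG_i$ and $1\le r\le q$. Multiplying \eqref{eq:dent} by $r/q$ shows that $r\mu_1+(r-1)\mu_2\le r(1-A_i/q)$ on $\Psi(L)$. Hence
\[e(r,r-1)\le a+r\Bigl(\epsilon-\frac{A_i}{q}\Bigr).\]
By \eqref{eq:small}, the vector $(r,r-1)$ is admissible and $e(r,r-1)+e(1,1)<a$. Since $\GG_i$ is path connected, the polynomial
\[W_i:=S_{(1,0)}(\Psi(L))\]
does not depend on $\Psi\in\GG_i$. Applying Proposition \ref{prop:prod} $q-1$ times gives
\begin{equation}\label{eq:W}
S_{(q,q-1)}(\Psi(L))=\pm V^{q-1}W_i.
\end{equation}

Now let $i\ne j$, and use Lemma \ref{lem:group} to choose $\Psi\in\GG_i$ with $\tau\Psi\in\GG_j$. The unitary map $\tau$ exchanges the first two coordinates. Thus \eqref{eq:W}, applied to $\tau\Psi$, gives
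\[S_{(q-1,q)}(\Psi(L))=\pm V^{q-1}W_j.\]
Applying \eqref{eq:dent} to both $\Psi$ and $\tau\Psi$, we find for the torus $\Psi(L)$ that
\[e(q,q-1)+e(q-1,q)\le2q-A_i-A_j-(4q-2)a<a.\]
The last inequality holds because $A_i+A_j\ge A_2+A_3$ and $a>a_0$. Proposition \ref{prop:prod} and \eqref{eq:V} now yield
\[V^{2q-2}W_iW_j=\pm V^{2q-1}.\]

Proposition \ref{prop:const} applies to $\Psi(L)$ for any $\Psi\in\GG_1$. It shows that $V\ne0$ and $V\ne\pm W_1^2$. Since $\Z[H_1(L)]$ is an integral domain, we may cancel and obtain $W_iW_j=\pm V$ for all $i\ne j$. But then
\[W_1^2\,V=\pm W_1^2\,W_2W_3=\pm(W_1W_2)(W_1W_3)=\pm V^2,\]
so $V=\pm W_1^2$. This contradiction shows that $\cL(X_q\times\C^{n-2})\le a_0$, and it completes the proof of Theorem \ref{thm:main}.\qed

\end{document}
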